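\documentclass{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\bs}{\boldsymbol}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\title{Directional errors of Holm's procedure under dependence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Users of Holm's step-down procedure usually report the sign of every
parameter declared nonzero. For independent normal statistics, it has
been known since 1980 that these additional claims are covered by the
nominal level $\alpha$. For correlated statistics the question has
remained open. We answer it positively for multivariate normal and
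Student statistics, with any correlation matrix, any means, any number
of hypotheses and any level. When only the margins are normal, the
answer is negative, and we show that the largest possible error
probability is equivalent to
$\alpha\sqrt{2\ln(1/\alpha)/\ln\ln(1/\alpha)}$ as $\alpha\to0$.
\end{abstract}

\section{Introduction}
This paper is concerned with the probability
\begin{align}
\Pr[\text{Holm's procedure rejects some $H_i$ with }\theta_iT_i\leq0],
\label{goal}
\end{align}
where $T_1,\dots,T_m$ are dependent statistics used for two-sided
tests of the hypotheses $H_i:\theta_i=0$.

The procedure of \citet{holm} examines the $p$-values in increasing
order. When $k$ hypotheses remain, it rejects the most significant one
if its $p$-value is at most $\alpha/k$, and stops otherwise. The
probability of rejecting a true hypothesis is at most $\alpha$ under
any dependence, which has made it a standard replacement for the
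Bonferroni correction. In applications, however, one concludes that a
treatment is better or worse than the control, and not merely that it
is different. A rejection with the wrong sign is then also an error,
and the relevant error rate is \eqref{goal}. Holm's argument does not
bound it. A false hypothesis can pass its share of the level to the
other tests on some outcomes, and be rejected with the wrong sign on
others.

\citet{shaffer} proved that \eqref{goal} is at most $\alpha$ for
independent statistics from a class of families which contains the
normal one. She also showed, using Cauchy variables, that a stagewise
procedure can exceed its level. \citet{holmt} treated Student
statistics with independent numerators and a common denominator.
\citet{liu} and \citet{finner} extended the result under independence
to step-up and other closed procedures. Dependence has proved much
harder. \citet{wbt} describe the directional control of closed
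procedures as largely open. Their computations show no excess in
typical multivariate Student problems, but do show an excess for
certain closed tests of nearly collinear contrasts. Other authors
obtain guarantees by changing the procedure or the hypotheses
\citep{bauer,guo,heller}. To our knowledge, the validity of the
original procedure for normal or Student statistics with a general
correlation matrix has been neither proved nor disproved. Numerical
evidence is a poor guide in such questions: the Benjamini--Hochberg
procedure, long believed to be valid for all two-sided Gaussian tests,
was recently shown not to be \citep{dobriban,lei}.

Our analysis of general copulas draws on an idea of \citet{tankov}. He describes the
joint tail of a copula $C$ by the logarithmic behavior of
$C(u^{\lambda_1},\dots,u^{\lambda_n})$ as $u\to0$, so that each
coordinate is extreme at its own rate $\lambda_i$, and the roles of
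the copula and of the margins are separated. An error of Holm's
procedure is an event of this type, since it consists of one wrong
rejection preceded by correct ones at smaller levels. What matters is
whether the wrong rejection can bring about the earlier ones at no
extra cost. For a Gaussian copula, Tankov's formula shows that the
only costless exceedances are those reached by the regression line,
and the earlier rejections lie beyond it. This observation
resembles our exact argument along regression lines. The result (see Theorem
\ref{main.thm}) is that for jointly normal or Student statistics,
$$
\Pr[\text{Holm's procedure rejects some $H_i$ with }\theta_iT_i\leq0]
\leq\alpha
$$
for all $m$, all means, all correlation matrices and all
$\alpha\in(0,1)$. For a general copula, on the other hand, exceedances
at all rates can be made costless simultaneously, and their
contributions add up. Summing them shows (see Theorem \ref{worst.thm})
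that the supremum $W(\alpha)$ of \eqref{goal} over all models with
unit-variance normal margins satisfies
$$
W(\alpha)\sim\alpha\sqrt{\frac{2\ln(1/\alpha)}{\ln\ln(1/\alpha)}}
\quad\text{as $\alpha\to0$.}
$$

Two devices in the first proof come from the multiple testing
literature. Bounding the contribution of each test conditionally on a
statistic which is sufficient under its null hypothesis is the method
of \citet{fithian}. Conditioning on the sign of a statistic, and
sharing the level among the statistics with that sign, appears in the
procedures of \citet{zhao}, \citet{ellis} and \citet{heller}. Here the
sharing takes place only in the analysis, and the procedure itself is
unchanged.

Section \ref{def.sec} defines the error rate and relates it to weak
tail dependence. Normal and Student statistics are treated in Section
\ref{gauss.sec}. Section \ref{copula.sec} deals with arbitrary copulas
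and ends with an example.

\paragraph{Remarks on notation}
We denote the standard normal density by $\phi$ and its survival
function by $\bar\Phi$. For $\nu\in\{1,2,\dots,\infty\}$, $G(t)$ is
the probability that a central Student variable with $\nu$ degrees of
freedom exceeds $t$ in absolute value, so that $G=2\bar\Phi$ for
$\nu=\infty$. Given $\alpha\in(0,1)$, the critical values $c_r>0$ are
defined by
$$
G(c_r)=\alpha/r,\quad r\in[1,\infty).
$$
They increase with $r$. The relation $f\sim g$ means that $f/g\to1$.
We shall use repeatedly the fact that multiplying a density by a
nonincreasing function, and normalizing, gives a stochastically
smaller law.

\section{Directional error rate}
\label{def.sec}
Throughout, $T_i=X_i/S$, where $X_i$ is normal with mean $\theta_i$
and variance $1$. If $\nu=\infty$ then $S=1$. Otherwise, $S>0$ is
independent of $\bs X=(X_1,\dots,X_m)$ and $\nu S^2$ has the
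$\chi^2_\nu$ distribution.

\begin{definition}
\emph{Holm's procedure} goes through the stages $k=m,m-1,\dots,1$. At
stage $k$ it selects, among the $k$ remaining hypotheses, one with the
largest $|T_i|$. If $|T_i|\geq c_k$, it rejects $H_i$ and claims that
$\theta_i$ has the sign of $T_i$. Otherwise it stops. We denote by $E$
the event that at least one claim is false. The \emph{directional
error rate} is $\Pr[E]$.
\end{definition}

\begin{remark}
The event $E$ includes the rejection of a true hypothesis, so that
$\Pr[E]$ is the probability \eqref{goal}. It is also known as the
mixed directional familywise error rate.
\end{remark}

\paragraph{Structure of the first error}
We identify the claim ``$\varepsilon\theta_j>0$'' with the pair
$(j,\varepsilon)$, where $\varepsilon=\pm1$. The set of false claims
is
$$
\cA=\{(j,\varepsilon):\varepsilon\theta_j\leq0\}.
$$
An index $j$ carries two false claims if $\theta_j=0$ and one
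otherwise. Let $\cA_1$ be the set of false claims with
$\theta_j\neq0$. For $a=(j,\varepsilon)\in\cA$ we put
$Y_a=\varepsilon X_j$, which has mean $-\mu_a$ with
$\mu_a=|\theta_j|$.

An \emph{outcome} is a point $(\bs x,s)$ with $\bs x\in\mathbb R^m$
and $s>0$, where $s=1$ if $\nu=\infty$. We write $y_a=\varepsilon x_j$
and call the claim $a\in\cA$ \emph{active} if $y_a>0$. The set $A$ of
active claims contains at most one claim for each index. Therefore, at
every outcome,
\begin{align}
|A\setminus\{a_{r+1},\dots,a_m\}|\leq r\quad
\text{for all distinct $a_{r+1},\dots,a_m\in\cA_1$.}\label{count}
\end{align}

\begin{definition}
For $a\in\cA$, let $F_a$ be the set of outcomes at which
\begin{align}
y_b\leq y_a\quad\text{for all $b\in\cA$,}\label{top}
\end{align}
and there exist $k\in\{1,\dots,m\}$ and distinct
$a_{k+1},\dots,a_m\in\cA_1$ such that
\begin{align}
y_a\geq c_ks\quad\text{and}\quad
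y_{a_r}\leq-\max(c_rs,y_a)\quad\text{for $k<r\leq m$.}\label{witness}
\end{align}
The list $(k;a_{k+1},\dots,a_m)$ is called a \emph{witness}.
\end{definition}

\begin{proposition}\label{first.prop}
On the event $E$, we have $(\bs X,S)\in F_a$ for some $a\in\cA$.
\end{proposition}
\begin{proof}
Let $a=(j,\varepsilon)$ be the first false claim made, and let $k$ be
its stage. Then $Y_a=|X_j|\geq c_kS$. The index $i$ rejected at a
stage $r>k$ received a true claim. Hence $\theta_i\neq0$, and its
unique false claim $a_r$ satisfies
$Y_{a_r}=-|X_i|\leq-\max(c_rS,|X_j|)$. All other indices satisfy
$|X_i|\leq|X_j|$, which gives \eqref{top}.
\end{proof}

\paragraph{Relation to weak tail dependence}
Condition \eqref{witness} asks for simultaneous exceedances at
different levels. The next proposition identifies, for a Gaussian
copula, the exceedances which accompany a given one at no cost on the
logarithmic scale.

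\begin{proposition}\label{free.prop}
Let $C$ be a Gaussian copula with nonsingular correlation matrix $R$
and let $\lambda_1,\dots,\lambda_n>0$. Then
$\ln C(u^{\lambda_1},\dots,u^{\lambda_n})\sim\ln u^{\lambda_1}$ as
$u\to0$ if and only if
$\sqrt{\lambda_i}\leq R_{1i}\sqrt{\lambda_1}$ for all $i$.
\end{proposition}
\begin{proof}
Put $\Sigma_{ij}=R_{ij}/\sqrt{\lambda_i\lambda_j}$. By
\citet[Proposition 2]{tankov}, the ratio
$\ln u/\ln C(u^{\lambda_1},\dots,u^{\lambda_n})$ converges to the
minimum of $\bs w^\top\Sigma\bs w$ over the probability simplex. This
minimum equals $1/\lambda_1=\Sigma_{11}$ if and only if it is attained
at the first vertex. By convexity, this happens if and only if
$\Sigma_{1i}\geq\Sigma_{11}$ for all $i$.
\end{proof}

In Holm's procedure, the rejections preceding an error have smaller
$p$-values than the error itself. For means close to zero this
corresponds to $\lambda_i\geq\lambda_1$, and since $R_{1i}<1$, such
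rejections are never costless. A limit statement cannot give an exact
level, and Proposition \ref{free.prop} only serves as an analogy. We
shall use its exact counterpart: if $y_b\leq-y_a<0$, and we decrease
$y_a$ to zero while moving $y_b$ with a slope in $[-1,1]$, then $b$
remains inactive. An error at stage $k$ is thus accompanied by a whole
segment of much more likely outcomes at which at most $k$ claims are
active.

\section{Directional error rate for normal and Student statistics}
\label{gauss.sec}

\begin{theorem}\label{main.thm}
Let $\bs X$ be a Gaussian vector with mean $\bs\theta\in\mathbb R^m$,
unit variances and an arbitrary, possibly singular, correlation
matrix. Then, for all $\nu\in\{1,2,\dots,\infty\}$ and
$\alpha\in(0,1)$,
$$
\Pr[E]\leq\alpha\Pr\big[\min_i\theta_iX_i\leq0\big]\leq\alpha .
$$
\end{theorem}

\begin{corollary}
In a linear model with independent homoscedastic normal errors and at
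least one residual degree of freedom, apply Holm's procedure to the
two-sided $t$-tests of any finite family of nonzero estimable linear
functions of the coefficients. Then the directional error rate is at
most $\alpha$.
\end{corollary}
\begin{proof}
Take for $X_i$ the least squares estimates divided by their true
standard deviations, and for $S$ the ratio of the estimated to the
true standard deviation of the errors.
\end{proof}

\begin{remark}
The corollary covers regression coefficients with any degree of
collinearity, comparisons with a control, and all pairwise comparisons
in unbalanced layouts. Theorem \ref{main.thm} makes no assertion about
statistics with separate variance estimates, or about procedures with
other critical values.
\end{remark}

To prove the theorem, we construct weights $w_a\geq0$, depending on
the outcome, whose sum is at most $1$ and which satisfy
$\Pr[(\bs X,S)\in F_a]\leq\alpha\,\E[w_a]$. The last inequality will
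be checked on each regression line separately.

\paragraph{Rays}
Let $\rho_{ab}\in[-1,1]$ be the correlation of $Y_a$ and $Y_b$. Fix
$a\in\cA$ and an outcome $(\bs x,s)$ with $y_a>0$. The
\emph{$a$-ray} through this outcome is the curve
$$
\bs x(\tau)=\bs x+(\tau-y_a)\operatorname{Cov}(\bs X,Y_a),\qquad
s(\tau)=\sqrt{(\ell^2-\tau^2)/\nu},\qquad 0<\tau<\ell,
$$
where $\ell^2=y_a^2+\nu s^2$. For $\nu=\infty$ we take $\ell=\infty$
and $s(\tau)=1$. Along the ray, $y_a=\tau$, each $y_b$ is an affine
function of $\tau$ with slope $\rho_{ab}$, and $s(\tau)$ is
nonincreasing. The $a$-rays form a partition of $\{y_a>0\}$.

The residual $\bs X-Y_a\operatorname{Cov}(\bs X,Y_a)$ is independent
of $(Y_a,S)$. Changing variables from $(Y_a,\nu S^2)$ to
$(Y_a,Y_a^2+\nu S^2)$, we see that, given $Y_a>0$ and the ray, the
parameter $\tau$ has a law $Q$ on $(0,\ell)$ with density proportional
to
\begin{align}
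e^{-\mu_a\tau}(\ell^2-\tau^2)^{\nu/2-1}\quad(\nu<\infty),\qquad
e^{-\mu_a\tau-\tau^2/2}\quad(\nu=\infty).\label{density}
\end{align}
The first lemma contains all that we need to know about this law.

\begin{lemma}\label{margin.lem}
On every $a$-ray the following holds.
\begin{itemize}
\item[(i)] $Q[\tau\geq t\,s(\tau)]\leq G(t)$ for all $t\geq0$.
\item[(ii)] If $\nu\geq2$, then for all $\tau_1\in(0,\ell)$ and
$d\geq0$, with $s_1=s(\tau_1)$,
$$
\int_{\tau_1}^{\ell}G\Big(d+\frac{\tau-\tau_1}{s_1}\Big)Q(d\tau)
\geq Q[\tau\geq\tau_1+(d+c_2)s_1].
$$
\end{itemize}
\end{lemma}
\begin{proof}
(i) If $\mu_a=0$, then $Y_a/S$ is a central Student variable, which is
independent of $Y_a^2+\nu S^2$ when $\nu<\infty$, and equality holds.
In general, the factor $e^{-\mu_a\tau}$ is nonincreasing, while
$\tau/s(\tau)$ is increasing.

(ii) Let $H$ have the law of $(\tau-\tau_1)/s_1$ under
$Q[\,\cdot\mid\tau>\tau_1]$, with density $f$ and survival function
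$\bar H$. For $2\leq\nu<\infty$, \eqref{density} shows that $f(v)$ is
proportional to
$$
e^{-\mu_as_1v}\Big(1-\frac{v^2}{\nu}-\frac{2\tau_1v}{\nu s_1}\Big)^{\nu/2-1}
$$
on the interval of those $v>0$ for which the bracket is positive. This
density is log-concave. It is also the product of
$(1-v^2/\nu)^{\nu/2-1}$ and a nonincreasing function on $(0,\sqrt\nu)$.
Now $(1-v^2/\nu)^{\nu/2-1}$ is proportional to the density of
$\sqrt\nu\,\tau/\ell$ when $\mu_a=0$, and
$\sqrt\nu\,\tau/\ell\leq\tau/s(\tau)$. Hence $\bar H\leq G$ by (i).
For $\nu=\infty$, $f(v)$ is proportional to
$e^{-(\mu_a+\tau_1)v}e^{-v^2/2}$, and both conclusions hold again.

Consider $\psi(u)=\bar H(d+\bar H^{-1}(u))$ for $u\in(0,1)$. This
function is locally absolutely continuous, with derivative
$f(d+v)/f(v)$ at $v=\bar H^{-1}(u)$. By log-concavity this ratio is
nonincreasing in $v$, hence nondecreasing in $u$, so that $\psi$ is
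convex. Since $\bar H(H)$ is uniform, Jensen's inequality gives
$$
\E[G(d+H)]\geq\E[\bar H(d+H)]\geq\psi(1/2)\geq\bar H(d+c_2).
$$
In the last step we used $\bar H(c_2)\leq G(c_2)=\alpha/2<1/2$. It
remains to multiply by $Q[\tau>\tau_1]$.
\end{proof}

\paragraph{Weights}
Suppose that an $a$-ray meets $F_a$. The parameters of the points of
intersection form a closed subset of $(0,\ell)$, which is bounded away
from zero because $\tau\geq c_1s(\tau)$. We call the point with the
smallest parameter the \emph{anchor} of the ray, and we select a
witness at the anchor, the first in some fixed enumeration. At every
outcome on the ray we denote by $k_a$ the integer $k$ of this witness,
and by $L_a$ its set $\{a_{k+1},\dots,a_m\}$. On rays which do not
meet $F_a$ we put $k_a=\infty$. In this way $k_a$ is defined whenever
$a$ is active.

Consider an outcome with $n=|A|\geq1$ active claims, and put
$$
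\kappa=\min\Big(n,\ \min_{b\in A}k_b\Big).
$$
If $\kappa=n$, let $w_a=1/n$ for all $a\in A$. If $\kappa<n$, take the
first $b\in A$ with $k_b=\kappa$, and let $w_a=1/\kappa$ for all
$a\in A\setminus L_b$. In this second case we say that the claims in
$A\cap L_b$ are \emph{screened} by $b$. All other weights are zero,
and so are all weights when $A=\emptyset$. The weights are
semialgebraic functions of the outcome, hence measurable. By
\eqref{count},
\begin{align}
\sum_{a\in\cA}w_a\leq\mathbf 1_{\{A\neq\emptyset\}},\label{sum}
\end{align}
and by construction
\begin{align}
w_a\geq\max(1/k_a,1/n)\quad
\text{if $a$ is active and not screened.}\label{lower}
\end{align}

A claim thus receives the weight $1/k_a$ that it needs, except where
it is screened. The second lemma shows that screening can only occur
well before the anchor, and that few claims are active just after it.

\begin{lemma}\label{screen.lem}
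Consider an $a$-ray whose anchor has parameter $\xi$, and suppose that
$a$ is screened at the point with parameter $\tau_0$. Then $\nu\geq2$
and
$$
d_0:=\frac{\xi-\tau_0}{s(\tau_0)}-c_2>0 .
$$
Moreover, the number $n(\tau)$ of active claims along the ray
satisfies
\begin{align}
\frac{\alpha}{n(\tau)}\geq
G\Big(d_0+\frac{\tau-\tau_0}{s(\tau_0)}\Big),\quad
\tau_0\leq\tau<\ell.\label{few}
\end{align}
\end{lemma}
\begin{proof}
Let $(\bs x,s)$ be the point in question, so that $y_a=\tau_0$ and
$s=s(\tau_0)$. Let $b$ be the claim which screens $a$, and write
$\rho=\rho_{ab}$. Let $(\bs x',s')$ be the anchor of the $b$-ray
through $(\bs x,s)$, and $(k;a_{k+1},\dots,a_m)$ its selected witness.

The claim $a$ is one of the $a_r$, so that
$y'_a\leq-\max(c_{k+1}s',y'_b)$ by \eqref{witness}. Since
$0<y_a=y'_a+\rho(y_b-y'_b)$, we get
$$
|y_b-y'_b|\geq\rho(y_b-y'_b)>\max(c_{k+1}s',y'_b).
$$
As $b$ is active, $y_b-y'_b>-y'_b$. It follows that
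\begin{align}
y_b>y'_b+c_{k+1}s',\qquad\rho>0,\qquad s\leq s'.\label{far}
\end{align}
If $\nu=1$, then $y_b<\sqrt{(y'_b)^2+(s')^2}\leq y'_b+s'$, while
$c_{k+1}\geq c_2>1$ because $G(1)=1/2$. This contradicts \eqref{far},
and so $\nu\geq2$.

We now have two inequalities,
$$
y_a-\rho y_b\leq-c_2s\qquad\text{and}\qquad
y_b-\rho y_a\leq(1-\rho)\xi .
$$
The first holds because $y_a-\rho y_b=y'_a-\rho y'_b\leq-c_2s'$. The
second holds because $y_b-\rho y_a$ is constant along the $a$-ray, and
\eqref{top} applies at its anchor. Adding them gives
$(1-\rho)(\xi-y_a-y_b)\geq c_2s$. Hence $0<\rho<1$ and
$\xi\geq y_a+y_b+c_2s$. Together with \eqref{far}, this yields
$$
d_0\geq y_b/s>c_{k+1}>0 .
$$

For $r>k$, moving along the $b$-ray gives
$$
y_{a_r}\leq-c_rs'+(y_b-y'_b)\leq(d_0-c_r)s.
$$
At the point of the $a$-ray with parameter $\tau=\tau_0+vs$, where
$v\geq0$, the coordinate $y_{a_r}$ is therefore at most
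$(d_0+v-c_r)s$. Let $r^*$ be the largest integer $r\leq m$ with
$c_r\leq d_0+v$. Then $r^*\geq k$, and $a_r$ is inactive for all
$r>r^*$. By \eqref{count}, $n(\tau)\leq r^*$, and so
$\alpha/n(\tau)\geq G(c_{r^*})\geq G(d_0+v)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main.thm}]
Fix $a\in\cA$. We show that on every $a$-ray,
\begin{align}
Q[F_a]\leq\alpha\int w_a\,dQ.\label{ray}
\end{align}
This is clear if the ray does not meet $F_a$. Otherwise let $\xi$ be
the parameter of its anchor, so that $Q[F_a]\leq Q[\tau\geq\xi]$.

Assume first that $a$ is screened nowhere on the ray. We have
$\xi\geq c_{k_a}s(\xi)$, and $\tau/s(\tau)$ is increasing. By Lemma
\ref{margin.lem}(i) and \eqref{lower},
$$
Q[\tau\geq\xi]\leq G(c_{k_a})=\frac{\alpha}{k_a}\leq\alpha\int w_a\,dQ.
$$

Assume now that $a$ is screened somewhere, and let $\tau_1$ be the
supremum of the parameters at which this happens. By Lemma
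\ref{screen.lem}, $\nu\geq2$ and $\tau_1\leq\xi<\ell$. Put
$s_1=s(\tau_1)$ and $d=(\xi-\tau_1)/s_1-c_2$. Letting $\tau_0$ tend to
$\tau_1$ in that lemma, we find by continuity that $d\geq0$ and that
\eqref{few} holds for $\tau>\tau_1$ with $(\tau_1,d)$ in place of
$(\tau_0,d_0)$. For such $\tau$ the claim $a$ is not screened, and so
$w_a\geq1/n(\tau)$. Lemma \ref{margin.lem}(ii) then gives
$$
\alpha\int w_a\,dQ\geq
\int_{\tau_1}^{\ell}G\Big(d+\frac{\tau-\tau_1}{s_1}\Big)Q(d\tau)
\geq Q[\tau\geq\tau_1+(d+c_2)s_1]=Q[\tau\geq\xi].
$$
This proves \eqref{ray}.

Since $F_a\subset\{y_a>0\}$, integrating \eqref{ray} over the rays
yields $\Pr[(\bs X,S)\in F_a]\leq\alpha\,\E[w_a]$. By Proposition
\ref{first.prop} and \eqref{sum},
$$
\Pr[E]\leq\alpha\sum_{a\in\cA}\E[w_a]\leq\alpha\Pr[A\neq\emptyset]
\leq\alpha\Pr\big[\min_i\theta_iX_i\leq0\big].\qedhere
$$
\end{proof}

\section{Directional error rate for arbitrary copulas}
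\label{copula.sec}
In this section $\nu=\infty$. Each $X_i$ is still normal with mean
$\theta_i$ and variance $1$, but the joint law is arbitrary. Let
$W(\alpha)$ be the supremum of $\Pr[E]$ over all $m$, all
$\bs\theta\in\mathbb R^m$ and all copulas.

\begin{theorem}\label{worst.thm}
Let $L=\ln(1/\alpha)$ and $\beta_0=\alpha\sqrt{2L/\ln L}$. Then
$W(\alpha)\sim\beta_0$ as $\alpha\to0$. The same is true if the
supremum is restricted to models in which all $\theta_i$ are nonzero.
\end{theorem}

Thus no bound of the form $\mathrm{const}\cdot\alpha$ follows from the
margins alone, although the error rate does tend to zero uniformly in
the number of hypotheses. For the proof, write $c=c_1$ and
$$
K(t)=\frac{\alpha}{2\bar\Phi(t)},\qquad
h(t)=\frac{\phi(t)}{\bar\Phi(t)}=\frac{K'(t)}{K(t)}.
$$
Then $K(c_r)=r$, and by the classical bounds on the Mills ratio,
$t\leq h(t)\leq t+1/t$ for $t>0$. The level $\alpha^\lambda$
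corresponds to a critical value close to $c\sqrt\lambda$. The
following lemma sums the contributions of all rates $\lambda\geq1$.

\begin{lemma}\label{rates.lem}
Fix $\gamma>0$, and define $z$ and $\delta$ by
$\bar\Phi(z)=\gamma\beta_0$ and $\delta=c-z$. As $\alpha\to0$, we have
$\delta\to0$, $\delta c\to\infty$, and for $p=0,1$,
$$
\frac\alpha2\int_c^\infty\Big(\frac tc\Big)^ph(t)e^{-\delta t}dt
\sim\frac{\beta_0}{2\gamma}.
$$
\end{lemma}
\begin{proof}
We have $c^2\sim z^2\sim2L$. With $M=2\gamma\beta_0/\alpha$,
$$
\int_z^ch(t)\,dt=\ln M\sim\tfrac12\ln L .
$$
Hence $\delta\sim(\ln M)/c$. Since $|h(t)-c|\leq\delta+1/z$ on
$[z,c]$, we also get $\delta c=\ln M+o(1)$. As $h(t)\sim t$ uniformly
in $t\geq c$, the substitution $t=c\sqrt\lambda$ shows that the
left-hand side in the lemma is equivalent to
$$
\frac{\alpha c^2}{4}\int_1^\infty\lambda^{p/2}e^{-\delta c\sqrt\lambda}
d\lambda\sim\frac{\alpha c^2e^{-\delta c}}{2\delta c}
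\sim\frac{2\alpha L}{M\ln L}=\frac{\beta_0}{2\gamma}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{worst.thm}]
\emph{Lower bound.} Fix $\gamma,\eta\in(0,1)$,
$\omega\in(2\gamma^2,2)$ and $q\in(\omega/2,1)$. Since $qe^{1-q}<1$,
we can choose an integer $i_0\geq2$, not depending on $\alpha$, such
that
\begin{align}
\sum_{r>i_0/\omega}q^{-1}(qe^{1-q})^r\leq\eta.\label{i0}
\end{align}
Let $\beta=\gamma\beta_0$, take $z$ and $\delta$ from Lemma
\ref{rates.lem}, and for $i\geq i_0$ put
$$
t_i=c_{i/\omega},\qquad\theta_i=t_i-z .
$$
For small $\alpha$ all these means are positive.

We first estimate the total probability available for wrong signs.
Comparing the sum with an integral, and using
$K(t)\bar\Phi(t+\delta)\geq\frac\alpha2e^{-\delta(t+\delta+1/c)}$ for
$t\geq c$, we obtain
$$
\sum_{i\geq i_0}\bar\Phi(c+\theta_i)\geq
\omega\int_{t_{i_0}}^\infty\bar\Phi(t+\delta)K(t)h(t)\,dt
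\geq(1+o(1))\frac{\omega\beta_0}{2\gamma}.
$$
Here Lemma \ref{rates.lem} applies because the interval $[c,t_{i_0}]$
contributes at most $\frac\alpha2\ln(i_0/\omega)=o(\beta_0)$ to its
left-hand side. As $\omega>2\gamma^2$, for small $\alpha$ there exist
a finite set $I$ of indices $i\geq i_0$ and numbers
$0\leq p_i\leq\bar\Phi(c+\theta_i)$ with $\sum_{i\in I}p_i=\beta$.

Take disjoint events $D_j$, $j\in I$, of probabilities $p_j$. Given
$D_j$, let the variables $X_i$, $i\in I$, be independent, where $X_j$
follows its normal law conditioned on $X_j\leq-c$, and every other
$X_i$ follows its normal law conditioned on $X_i\geq t_i$. For each
$i$, this uses mass $p_i$ from a lower tail of probability
$\bar\Phi(c+\theta_i)$, and mass $\beta-p_i$ from a disjoint upper
tail of probability $\beta$. We can therefore define $X_i$ outside
$\bigcup_jD_j$ so that its law is exactly $N(\theta_i,1)$.

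Given $D_j$, we have $X_i=t_i+V_i$ for $i\neq j$, where the $V_i$ are
independent copies of the overshoot $V$ of a standard normal variable
above $z$. Let $B_r$ be the number of $i\neq j$ with $X_i<c_r$. It
vanishes for $r\leq i_0/\omega$. For $v\geq0$, the number of $i$ with
$t_i<c_r-v$ is zero if $c_r-v\leq c$, and otherwise it is at most
$\omega K(c_r-v)\leq\omega re^{-cv}$. Since $cV$ converges in law to a
standard exponential variable, $\E[e^{-cV}]\to1/2$. Hence, for small
$\alpha$, we have $\E[B_r\mid D_j]\leq qr$ for all $r$. Markov's
inequality applied to $q^{-B_r}$ gives
$$
\Pr[B_r\geq r-1\mid D_j]\leq q^{-1}(qe^{1-q})^r .
$$
By \eqref{i0}, with conditional probability at least $1-\eta$ we have
$B_r\leq r-2$ for all integers $r\geq2$. Also, $|X_i|\geq c_1$ for all
$i$. For every $r$, fewer than $r$ of the $|X_i|$ are then below
$c_r$. All hypotheses are rejected, and $H_j$ receives the wrong sign.
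Thus $W(\alpha)\geq(1-\eta)\gamma\beta_0$ for small $\alpha$, and we
let $\gamma\to1$ and $\eta\to0$.

\emph{Upper bound.} Changing signs, we may assume that all
$\theta_i\geq0$. Fix $\eta>0$ and suppose that, along a sequence
$\alpha\to0$, there are models with $\Pr[E]\geq(1+2\eta)\beta_0$. Put
$\gamma=1+\eta$ and $\beta=\gamma\beta_0$, and take $z$ and $\delta$
from Lemma \ref{rates.lem}. On $E$, let $k$ be the stage of the first
false claim. Let $k^*$ be the smallest integer such that
$E^*=E\cap\{k\leq k^*\}$ has probability at least $\beta$. Then
\begin{align}
\Pr[E\cap\{k\geq k^*\}]\geq\eta\beta_0.\label{late}
\end{align}
On $E^*$, the variable rejected at a stage $r>k^*$ is at least $c_r$.
Hence, for every $t$, at most $\max(k^*,K(t))$ variables are smaller
than $t$. Taking expectations conditionally on $E^*$ gives
\begin{align}
\sum_i\Big(1-\frac{\bar\Phi(t-\theta_i)}{\beta}\Big)_+
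\leq k^*+K(t)\mathbf 1_{\{t\geq c\}}.\label{constraint}
\end{align}

We first show that $k^*$ is bounded. Let $u=c_{k^*}$ and define $z'$
by $\bar\Phi(z')=\beta/2$. By \eqref{constraint}, the number $N(v)$ of
indices with $\theta_i\leq v$ is at most twice the right-hand side of
\eqref{constraint} at $t=v+z'$. Using the identity
\begin{align}
K(t)\phi(t+\Delta)=\frac\alpha2h(t)e^{-\Delta t-\Delta^2/2},
\label{identity}
\end{align}
we obtain
\begin{align*}
\sum_i\bar\Phi(u+\theta_i)&=\int_0^\infty N(v)\phi(u+v)\,dv
\leq2k^*\bar\Phi(u)+2\int_c^\infty K(t)\phi(t+u-z')\,dt\\
&\leq\alpha+e^{-(u-c)c}\,\alpha\int_c^\infty h(t)e^{-(c-z')t}dt
=\alpha+e^{-(u-c)c}\,O(\beta_0),
\end{align*}
where Lemma \ref{rates.lem} was applied with $\gamma/2$. The
probability in \eqref{late} is at most twice this sum, and
$\alpha=o(\beta_0)$. Therefore $(u-c)c=O(1)$, and
$\ln k^*=\int_c^uh(t)\,dt=O(1)$.

Now let $g(t)=\phi(t+\delta)\{1+(t+\delta)/z\}$. Integration by parts
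shows that
$$
\int_0^\infty(1-e^{-zv})\,g(\theta_i+z+v)\,dv=\bar\Phi(c+\theta_i).
$$
Moreover, $1-\bar\Phi(z+v)/\beta\geq1-e^{-zv}$ for $v\geq0$. We
multiply \eqref{constraint} by $g(t)$ and integrate over $t\geq z$. By
\eqref{identity} and Lemma \ref{rates.lem} with $p=0$ and $p=1$,
$$
\sum_i\bar\Phi(c+\theta_i)\leq
k^*\Big(\bar\Phi(c)+\frac{\phi(c)}{z}\Big)+\int_c^\infty K(t)g(t)\,dt
\leq O(\alpha)+(1+o(1))\frac{\beta_0}{\gamma}.
$$
There are at most $k^*$ true hypotheses, because on $E^*$ none of them
is rejected before stage $k$. Every false claim $a$ that is made
requires $Y_a\geq c$, and so
$$
\Pr[E]\leq\frac{k^*\alpha}{2}+\sum_i\bar\Phi(c+\theta_i)
\leq(1+o(1))\frac{\beta_0}{1+\eta}.
$$
This contradicts our assumption and completes the proof.
\end{proof}

\paragraph{Example}
Without joint normality, the level can be exceeded with only two
hypotheses. Let $\alpha\leq1/2$, $\theta_1=0$ and $\theta_2=c_2-c_1$.
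The events $\{c_1\leq|X_1|<c_2\}$ and $\{X_2\geq c_2\}$ both have
probability $\alpha/2$. Choose a copula under which they coincide and
$\{X_2\leq-c_2\}\subset\{|X_1|<c_1\}$. Then $H_1$ is rejected whenever
$|X_1|\geq c_1$, and $H_2$ receives the wrong sign whenever
$X_2\leq-c_2$. Hence
$$
\Pr[E]=\alpha+\bar\Phi(2c_2-c_1).
$$
For $\alpha=0.05$ we have $c_1\approx1.960$ and $c_2\approx2.241$, and
the error rate is approximately $0.0558$. By Theorem \ref{main.thm},
no Gaussian copula with these margins gives more than $0.05$.

\paragraph{Comparison with pairs of one-sided tests}
A simple way to control directional errors under any copula is to
apply Holm's procedure to the $2m$ one-sided hypotheses
$\theta_i\leq0$ and $\theta_i\geq0$ (see \citealp{bauer}, and
\citealp{guo}, for procedures based on such pairs). When $k$ signs
remain undecided, this compares the two-sided $p$-values with
$2\alpha/(m+k)$ instead of $\alpha/k$, and so it never reaches twice
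the Bonferroni threshold. For $m=20$ and $\alpha=0.05$, the last
normal critical value is $2.82$ instead of $1.96$. Theorem
\ref{main.thm} shows that for jointly normal or Student statistics
this loss of power is unnecessary.

\begin{thebibliography}{99}
\bibitem[Bauer et~al.(1986)]{bauer}
P.~Bauer, P.~Hackl, G.~Hommel and E.~Sonnemann.
Multiple testing of pairs of one-sided hypotheses.
\emph{Metrika}, 33:121--127, 1986.

\bibitem[Dobriban(2026)]{dobriban}
E.~Dobriban.
The Benjamini--Hochberg procedure can fail to control the FDR for
correlated two-sided Gaussian tests. arXiv:2607.12208, 2026.

\bibitem[Ellis et~al.(2020)]{ellis}
J.~L. Ellis, J.~Pecanka and J.~J. Goeman.
Gaining power in multiple testing of interval hypotheses via
conditionalization. \emph{Biostatistics}, 21:e65--e79, 2020.

\bibitem[Finner(1999)]{finner}
H.~Finner.
Stepwise multiple test procedures and control of directional errors.
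\emph{Ann. Statist.}, 27:274--289, 1999.

\bibitem[Fithian and Lei(2022)]{fithian}
W.~Fithian and L.~Lei.
Conditional calibration for false discovery rate control under
dependence. \emph{Ann. Statist.}, 50:3091--3118, 2022.

\bibitem[Guo and Romano(2015)]{guo}
W.~Guo and J.~P. Romano.
On stepwise control of directional errors under independence and some
dependence. \emph{J. Statist. Plann. Inference}, 163:21--33, 2015.

\bibitem[Heller and Solari(2024)]{heller}
R.~Heller and A.~Solari.
Simultaneous directional inference.
\emph{J. R. Stat. Soc. Ser. B}, 86:650--670, 2024.

\bibitem[Holm(1979a)]{holm}
S.~Holm.
A simple sequentially rejective multiple test procedure.
\emph{Scand. J. Statist.}, 6:65--70, 1979.

\bibitem[Holm(1979b)]{holmt}
S.~Holm.
A stagewise directional test based on $t$ statistics.
Research report, Chalmers University of Technology, 1979.

\bibitem[Lei(2026)]{lei}
L.~Lei.
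How much can Gaussian dependence inflate the Benjamini--Hochberg
procedure's FDR? arXiv:2607.14812, 2026.

\bibitem[Liu(1997)]{liu}
W.~Liu.
Control of directional errors with step-up multiple tests.
\emph{Statist. Probab. Lett.}, 31:239--242, 1997.

\bibitem[Shaffer(1980)]{shaffer}
J.~P. Shaffer.
Control of directional errors with stagewise multiple test procedures.
\emph{Ann. Statist.}, 8:1342--1347, 1980.

\bibitem[Tankov(2016)]{tankov}
P.~Tankov.
Tails of weakly dependent random vectors.
\emph{J. Multivariate Anal.}, 145:73--86, 2016. arXiv:1402.4683.

\bibitem[Westfall et~al.(2013)]{wbt}
P.~H. Westfall, F.~Bretz and R.~D. Tobias.
Directional error rates of closed testing procedures.
\emph{Stat. Biopharm. Res.}, 5:345--355, 2013.

\bibitem[Zhao et~al.(2019)]{zhao}
Q.~Zhao, D.~S. Small and W.~Su.
Multiple testing when many $p$-values are uniformly conservative, with
application to testing qualitative interaction in educational
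interventions. \emph{J. Amer. Statist. Assoc.}, 114:1291--1304, 2019.
\end{thebibliography}
\end{document}
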